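\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calA}{\mathcal A}
\newcommand{\calS}{\mathcal S}
\newcommand{\calU}{\mathcal U}
\newcommand{\calV}{\mathcal V}
\newcommand{\calW}{\mathcal W}
\newcommand{\calY}{\mathcal Y}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bfn}{\mathbf n}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\SC}{\mathrm{SC}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
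\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\newcommand{\psm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\numberwithin{equation}{section}

\title{Relations among special cycles and central $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study linear relations among Kudla's special cycles in the Chow groups of compact unitary Shimura varieties of signature $(p,1)$. The conjecture of Beilinson and Bloch predicts that a homologically trivial cycle can be non-zero only if an $L$-function vanishes. We prove a theorem of this kind for special cycles, in every codimension and at every level: on each Hecke eigenspace, rational and numerical equivalence agree, unless an explicit partial $L$-function vanishes at one of finitely many points. For an automorphic system of eigenvalues, such a zero is either a central zero of the kind that the conjecture predicts, or a trivial zero.
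\end{abstract}

\tableofcontents

\section{Introduction}

This paper determines the linear relations among special cycles in the Chow groups of unitary Shimura varieties, on those Hecke eigenspaces where a certain $L$-function does not vanish.

Let $E$ be a CM field whose maximal totally real subfield $F$ is different from $\bbQ$. Let $V$ be a Hermitian space over $E$ of dimension $m=p+1\geq 2$, of signature $(p,1)$ at one real place $\sigma_1$ and positive definite at the others. In particular, $V$ is anisotropic. Put $H=\mathrm U(V)$, and let $\bbD$ be the ball of negative lines in $V_{\sigma_1}$. For a neat compact open subgroup $K\subset H(\bbA_f)$, the Shimura variety
\begin{equation}
X=H(F)\backslash \bbD\times H(\bbA_f)/K
\end{equation}
is smooth and projective of dimension $p$. We write $\CH^n(X)$ for its Chow groups with complex coefficients, and $c\in\CH^1(X)$ for the class of the cotautological bundle.

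To a Hermitian matrix $T\in\Herm_n(E)$ and a $K$-invariant Schwartz function $\varphi$ on $V(\bbA_f)^n$, Kudla \cite{Kud97} attaches a special cycle $Z(T,\varphi)\in\CH^n(X)$. Let $\SC^n\subset\CH^n(X)$ be the span of these classes.

Kudla conjectured that the generating series of the special cycles is a modular form. For orthogonal groups over $\bbQ$ this is due to Borcherds, Zhang and Bruinier--Raum \cite{Bor,Zha,BR}. Over totally real fields, Yuan--Zhang--Zhang \cite{YZZ} proved the modularity of the Fourier--Jacobi coefficients, and Sankaran \cite{San} lifted it to arithmetic Chow groups. In the unitary setting above, Liu \cite{Liu} reduced the conjecture to a convergence statement, which Raum \cite{Rau} has recently proved.

Modularity amounts to an infinite list of relations in $\SC^n$. It does not say whether the list is complete, or whether a relation that holds in cohomology also holds in the Chow group. The structure of the ring of special cycles was taken up by Kudla in \cite{Kud20}. For orthogonal groups, it can be determined in codimensions one and two, under conditions on the lattice, from the injectivity of the Kudla--Millson lift. This is due to Bruinier \cite{Bru} and Kiefer--Zuffetti; see Bruinier--Zuffetti \cite{BZ}. The complementary question, which cohomology classes are spanned by special cycles, is treated by Bergeron--Millson--M{\oe}glin \cite{BMM}.

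The cycle class map is not always injective on $\SC^n$, as Heegner points already show; see Li--Liu \cite{LL} for higher dimensions. The conjecture of Beilinson and Bloch \cite{Bei,Blo} predicts that any such failure is accounted for by a zero of an $L$-function.

To state our result, fix a finite set $S$ of places of $F$ outside of which all the data are unramified (Section~\ref{sec:notation}). Let $\bbT$ be the spherical Hecke algebra of $H$ away from $S$. As we will see, $\SC^n$ is the direct sum of its eigenspaces $\SC^n_\xi$, indexed by characters $\xi$ of $\bbT$. Let $L^S(s,\xi)$ be the standard $L$-function of $\xi$, an Euler product of degree $m$ over $E$. For $k\geq0$, set
\begin{equation}
\zeta_{[k]}(s)=\prod_{i=1}^k\zeta_E^S\Big(s+\frac{k+1}2-i\Big),\qquad \zeta_{[-k]}(s)=\zeta_{[k]}(s)^{-1}.
\end{equation}
Suppose that $\xi$ occurs in some $\SC^n$, and let $j=j(\xi)$ be the least codimension in which it does. The \emph{reduced $L$-function} of $\xi$ is
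\begin{equation}\label{eqn:Lred}
L^S_\red(s,\xi)=L^S(s,\xi)/\zeta_{[k]}(s),\qquad k=k(\xi)=\max(m-2j,0).
\end{equation}
It is meromorphic on $\bbC$. When $k>0$, the factors removed correspond to a string of Tate classes in codimensions $j,\dots,p-j$.

\begin{theorem}\label{thm:main}
Let $j=j(\xi)\leq n\leq p$, and suppose that $L^S_\red(s,\xi)$ has no zero in the set
\begin{equation}\label{eqn:points}
\frac{|m-2n|+1}{2}+\bbZ_{\geq0}.
\end{equation}
Then rational, homological and numerical equivalence coincide on $\SC^n_\xi$. More precisely:
\begin{enumerate}[(i)]
\item If $n\leq p-j$, then $c^{n-j}\colon\SC^j_\xi\to\SC^n_\xi$ is an isomorphism, and no non-zero element of $\SC^n_\xi$ is numerically trivial.
\item If $n>p-j$, then $\SC^n_\xi=0$.
\end{enumerate}
\end{theorem}

Only finitely many of the points \eqref{eqn:points} matter, because the Euler product converges for large $s$. In case (i), Proposition~\ref{prop:cuspidal} describes $\SC^j_\xi$ in terms of cusp forms of genus $j$.

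We now compare the hypothesis with the conjecture. For a unitary cuspidal representation $\tau$ of $\GL_d(\bbA_E)$, let $\tau[k]$ denote the isobaric sum of the twists $\tau|\det|^{(k+1)/2-i}$, $1\leq i\leq k$. Say that $\xi$ has \emph{parameter} $\boxplus_i\tau_i[k_i]$ if this representation of $\GL_m(\bbA_E)$ has the Satake parameters of $\xi$ outside $S$, and the infinitesimal character of the trivial representation. The $\xi$-part of $H^{2n-1}(X)$ is expected to be built from the Galois representations of those $\tau_i$ for which $k_i-|m-2n|$ is positive and odd. Beilinson and Bloch therefore predict that a non-zero homologically trivial class in $\SC^n_\xi$ forces $L(1/2,\tau_i)=0$ for one of them.

\begin{corollary}\label{cor:central}
Suppose that $\xi$ has parameter $\boxplus_i\tau_i[k_i]$, and that $\SC^n_\xi$ contains a non-zero numerically trivial class. Then there is an index $i$, with $\tau_i$ non-trivial and $e:=k_i-|m-2n|>0$, for which one of the following holds.
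\begin{enumerate}[(a)]
\item The integer $e$ is odd, and $L^S(1/2,\tau_i)=0$.
\item The function $L^S(s,\tau_i)$ has a trivial zero, that is, a zero with $s\leq0$, in $1-e/2+\bbZ_{\geq0}$.
\end{enumerate}
\end{corollary}

Condition (b) is local: it says that an Euler factor of $\tau_i$ at a place in $S$ has a pole. There are also cases in which the hypothesis of the theorem holds automatically.

\begin{corollary}\label{cor:auto}
\begin{enumerate}[(i)]
\item If $n\leq(p+1)/3$, then every numerically trivial class in $\SC^n$ is zero.
\item If the Satake parameters of $\xi$ have absolute value one, then $\SC^n_\xi=0$ whenever $|m-2n|\geq2$. In particular, for $m$ even, the arithmetic theta lifts of tempered cusp forms of genus $m/2$ are annihilated by $c$ in the Chow ring.
\end{enumerate}
\end{corollary}

The only rational equivalences used in the proof are those supplied by modularity. Under the hypothesis of the theorem, modularity thus accounts for all relations.

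The proof has two parts. Modularity shows that $\SC^n$ is spanned by the arithmetic theta lifts of cusp forms of genus at most $n$, multiplied by powers of $c$. For genus less than $m/2$, the intersection pairing on these lifts is an $L$-value times a product of local doubling pairings. In Section~\ref{sec:local} we show that the local pairings are non-degenerate on the big theta lifts. For earlier results on big theta lifts, obtained by other methods, see \cite{CZ,Han}.

This leaves the classes that ought to vanish, and intersection numbers say nothing about those. A non-zero linear functional on them gives a holomorphic automorphic form of low weight. Using the non-vanishing of $L^S_\red$, we raise the genus of this form repeatedly, by taking leading Laurent coefficients of Eisenstein series, until it becomes singular. A singular form determines a totally definite Hermitian space, which turns out to agree with $V$ at all finite places. The product formula forbids this. The idea of raising the genus into the singular range comes from Weissauer \cite{Wei} and M{\oe}glin \cite{Moe}. Here it has to be applied to forms that need not be square-integrable.

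The theorem falls short of the full conjecture for special cycles in two respects. We do not know how to remove alternative (b) from Corollary~\ref{cor:central}, and we prove no non-vanishing of cycles when a central value is zero.

\section{Preliminaries}

\subsection{Notation}\label{sec:notation}

\begin{itemize}
\item Let $\bbA$ be the adeles of $F$, and $\epsilon$ the quadratic character of $E/F$. On $\bbA_E$ and on $E_v=E\otimes F_v$, we write $|a|=|N_{E/F}(a)|_F$. Fix the standard additive character $\psi$ of $\bbA/F$, and a unitary Hecke character $\chi$ of $E$ with $\chi|_{\bbA^\times}=\epsilon^m$.

\item The set $S$ contains the archimedean and dyadic places, and those where $E$, $\psi$ or $\chi$ ramifies. We assume that $K=K_S\prod_{v\notin S}K_v$, where $K_v$ is the stabilizer of a self-dual lattice $\Lambda_v$. There is no condition on $K_S$.

\item Let $G_n$ be the unitary group of the skew-Hermitian form $\psm{0&1_n\\-1_n&0}$ on the space $E^{2n}$ of row vectors. Let $P_t\subset G_n$ be the standard parabolic subgroup with Levi factor $\GL_{t/E}\times G_{n-t}$. Its modulus character is $|\det|^{2n-t}$. The Siegel parabolic $P_n$ is generated by the elements $\bfm(a)=\diag(a,{}^t\bar a^{-1})$ and $\bfn(b)=\psm{1&b\\0&1}$.

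\item For $x\in V^n$, let $T(x)$ be its Gram matrix. In the Weil representation $\omega$ attached to $(\psi,\chi)$, the group $H$ acts linearly on Schwartz functions, and
\begin{equation}\label{eqn:weil}
\omega(\bfn(b)\bfm(a))\varphi(x)=\psi(\tr bT(x))\,\chi(\det a)|\det a|^{m/2}\varphi(xa).
\end{equation}
We put $\calS_n=S(V(\bbA_f)^n)^K$.

\item For a representation $\pi$ of $G_n(\bbA_f)$ that is unramified outside $S$, we write $L^S(s,\pi)$ for the partial $L$-function of its base change twisted by $\chi^{-1}$.

\item We set $s_n=(2n-m+1)/2$. For $k\geq1$, the function $\zeta_{[k]}$ has a simple pole at $(k+1)/2$, and is finite and non-zero at all larger real numbers.
\end{itemize}

\subsection{Holomorphic automorphic forms}\label{sec:holomorphic}

A function on $G_n(\bbA)$ has \emph{weight $m$} if it transforms under the standard maximal compact subgroup at infinity like the Gaussian attached to a totally positive space of dimension $m$. Let $\calA_n$ be the space of holomorphic automorphic forms of weight $m$. It is an admissible representation of $G_n(\bbA_f)$. We fix an orthogonal decomposition of its subspace of cusp forms into irreducible representations.

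The Fourier expansion of $f\in\calA_n$ is supported on totally positive semidefinite matrices $T$. The constant term $f_{P_t}$ is the sum of the terms with $T=\diag(0_t,T')$. Define the \emph{depth} $d(f)$ to be the largest $t$ with $f_{P_t}\neq0$; equivalently, it is the largest corank of a matrix $T$ that occurs in $f$. Cusp forms have depth zero. The depth of a subspace is the largest depth of its elements.

The form $f_{P_t}$ is invariant under $\SL_t$ at infinity, and hence under $\SL_t(\bbA_E)$ by strong approximation. On the Levi factor, it is a finite sum of terms $\chi'(\det)|\det|^{m/2}\otimes f'$, with $\chi'$ unitary and $f'\in\calA_{n-t}$. Thus $f$ has cuspidal components only along the Levi factors $\GL_1^t\times G_{n-t}$ with $t\leq d(f)$, and their normalized exponents are
\begin{equation}\label{eqn:exponents}
(\lambda_1,\dots,\lambda_t),\qquad \lambda_i=i-s_n,\qquad \lambda_1+\dots+\lambda_i=\tfrac i2\big(i-(2n-m)\big).
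\end{equation}
Langlands' criterion says that an automorphic form is square-integrable if and only if all partial sums of its cuspidal exponents are negative. Together with the bound for a form in terms of its exponents \cite[I.4.1, I.4.11]{MW}, this gives:

\begin{lemma}\label{lem:L2}
A form $f\in\calA_n$ is square-integrable if and only if $d(f)=0$ or $d(f)<2n-m$. If $d(f)\leq2n-m$, then $f\bar f'$ is integrable for every square-integrable $f'\in\calA_n$.\qed
\end{lemma}

\subsection{Spectral measures}

Let $v$ be a finite place. The restriction of a unitary representation of $G_n(F_v)$ to the group of elements $\bfn(b)$ is described by a projection-valued measure on $\Herm_n(E_v)$, its \emph{spectral measure}. We call the representation \emph{non-singular} if the singular matrices have measure zero.

\begin{theorem}[Howe, Li, Scaramuzzi \cite{How82,Li89,Sca}]\label{thm:rank}
Let $\pi$ be an irreducible unitary representation of $G_n(F_v)$. Either $\pi$ is non-singular, or its spectral measure is concentrated on the $\GL_n(E_v)$-orbit of one singular matrix $T$. In the second case, suppose that $E_v$ is a field, and let $V'$ be the non-degenerate quotient of the Hermitian space defined by $T$. Then $\pi$ is a quotient of the Weil representation on $S(V'^n)$, for a suitable unitary character $\chi'$ in place of $\chi$.
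\end{theorem}

\begin{lemma}\label{lem:support}
Let $\Pi\subset\calA_n$ be irreducible and square-integrable. The support of the spectral measure of $\Pi_v$ is the closure of the set of matrices $T$ that occur in the Fourier expansions of $\Pi$. In particular, if $\Pi$ is cuspidal, then $\Pi_v$ is non-singular.
\end{lemma}
\begin{proof}
The spectral projector of a compact open set $C$ is convolution with the Fourier transform of its characteristic function. At points $g\in G_n(\bbA)$ with $g_v=1$, it deletes the terms with $T\notin C$ from the Fourier expansion. By weak approximation, an automorphic form is determined by its values at such points. This proves the first claim. The second follows from Theorem~\ref{thm:rank}, since the matrices that occur in a cusp form are non-singular.
\end{proof}

\subsection{Special cycles and theta lifts}

Suppose that $x\in V^n$ spans a totally positive subspace, and let $H_x$ be its stabilizer. For $h\in H(\bbA_f)$, let $Z(x,h)$ be the pushforward to $X$ of the Shimura variety of $H_x$ of level $H_x(\bbA_f)\cap hKh^{-1}$, translated by $h$. For $T=T(x)$ and $\varphi\in\calS_n$, set
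\begin{equation}
Z(T,\varphi)=c^{\,n-\rk T}\sum_{h\in H_x(\bbA_f)\backslash H(\bbA_f)/K}\varphi(h^{-1}x)\,Z(x,h).
\end{equation}
For all other $T$, set $Z(T,\varphi)=0$. The map $\varphi\mapsto Z(T,\varphi)$ is $\bbT$-equivariant, as is multiplication by $c$. The classes $Z(T,\varphi)$ with $\rk T\leq i$ span $c^{n-i}\SC^i$, and $\SC^0=\bbC\cdot[X]$.

Let $W_T$ be the holomorphic Whittaker function of weight $m$, and put
\begin{equation}
\phi_n(g,\varphi)=\sum_TZ(T,\omega(g_f)\varphi)\,W_T(g_\infty),\qquad g\in G_n(\bbA).
\end{equation}

\begin{theorem}[{Liu \cite[I, Theorem 3.5]{Liu}, Raum \cite[Theorem A]{Rau}}]\label{thm:modularity}
For $n\leq p$ and $\varphi\in\calS_n$, the series $\phi_n(\cdot,\varphi)$ lies in $\calA_n\otimes\CH^n(X)$.
\end{theorem}

For an irreducible admissible representation $\pi$ of $G_n(\bbA_f)$, consider the space of coinvariants
\begin{equation}
\calU(\pi)=(\calS_n\otimes\pi^\vee)_{G_n(\bbA_f)}.
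\end{equation}
Its dual is $\mathrm{Hom}_{G_n(\bbA_f)}(\calS_n,\pi)$. For $v\notin S$, the $G_n(F_v)$-module $S(V_v^n)^{K_v}$ is generated by the characteristic function of $\Lambda_v^n$; see \cite{How79} and \cite[Ch.~5]{MVW}. Hence, if $\calU(\pi)\neq0$, then $\pi$ is unramified outside $S$, and the local factor of $\calU(\pi)$ at $v\notin S$ is the line spanned by the unramified vector. So $\bbT$ acts on $\calU(\pi)$ by a character $\xi_\pi$. The unramified theta correspondence (\cite{Kud86}, \cite[II, Appendix]{Liu}) gives the identity of Euler products
\begin{equation}\label{eqn:matching}
L^S(s,\pi)=L^S(s,\xi_\pi)\,\zeta_{[2n-m]}(s).
\end{equation}

If $\pi\subset\calA_n$ is cuspidal, we identify $\pi^\vee$ with $\bar\pi$, and define the \emph{arithmetic theta lift}
\begin{equation}
\Theta\colon\calU(\pi)\to\SC^n,\qquad \Theta(\varphi\otimes\bar f)=\int_{G_n(F)\backslash G_n(\bbA)}\phi_n(g,\varphi)\overline{f(g)}\,dg.
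\end{equation}
Denote its image by $\Theta(\pi)$. For $n=0$, this is $\SC^0$.

\begin{lemma}\label{lem:span}
The algebra $\bbT$ acts semisimply on $\SC^n$, and
\begin{equation}\label{eqn:span}
\SC^n_\xi=\sum_{i=0}^n\ \sum_{\substack{\pi\subset\calA_i\ \mathrm{cuspidal}\\ \xi_\pi=\xi}}c^{n-i}\,\Theta(\pi).
\end{equation}
\end{lemma}
\begin{proof}
Let $\lambda$ be a linear functional on $\SC^n$ that vanishes on $c\,\SC^{n-1}$ and on every $\Theta(\pi)$ with $\pi\subset\calA_n$. Then $\lambda(\phi_n(\cdot,\varphi))$ has no singular Fourier coefficients, so it is a cusp form. It is also orthogonal to all cusp forms, and hence zero. Thus $\lambda=0$, and the lemma follows by induction on $n$.
\end{proof}

In particular, by \eqref{eqn:matching} and the doubling method, $L^S(s,\xi)$ is meromorphic for every $\xi$ that occurs in $\SC^n$.

\section{The local pairing}\label{sec:local}

In this section we work at a finite place, which we drop from the notation. So $E$ is either a quadratic field extension of $F$ or $F\times F$. Fix $1\leq j\leq m$. Let $G=G_j(F)$, let $P=MN$ be the Siegel parabolic, and let $U$ be the stabilizer of $\mathcal O_E^{2j}$, so that $G=PU$. Put $\nu(\bfn(b)\bfm(a)u)=|\det a|$ for $u\in U$. The modulus character of $P$ is $\nu^j$.

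Let $\pi$ be an irreducible unitary representation of $G$. We give $\calW=S(V^j)\otimes\bar\pi$ the diagonal action of $G$ and its natural inner product.

We recall the doubling integrals \cite{GPSR,Li92}. Let $W=E^{2j}$, and let $\calY$ be the compact space of Lagrangian subspaces of $W\oplus W^-$. Taking graphs identifies $G$ with a dense open subset of $\calY$. Let $I(s)$ be the degenerate principal series of $\mathrm U(W\oplus W^-)$ obtained by normalized induction from $\chi(\det)|\det|^{s+(m-2j)/2}$. It consists of the locally constant sections of a line bundle on $\calY$. For a holomorphic section $\Phi_s$ and $f,f'\in\pi$, the integral
\begin{equation}\label{eqn:zeta}
Z(s,\Phi,f,f')=\int_G\Phi_s(g,1)\,\overline{\langle\pi(g)f,f'\rangle}\,dg
\end{equation}
converges for $\mathrm{Re}(s)\gg0$ and has a meromorphic continuation. A pair $\varphi,\varphi'\in S(V^j)$ determines a Siegel--Weil section, for which
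\begin{equation}\label{eqn:SW section}
\Phi_s(g,1)=\langle\omega(g)\varphi,\varphi'\rangle\,\Delta(g)^s.
\end{equation}
Here $\Delta(g)^{-1}$ is the norm of the Pl\"ucker vector of the matrix $(1,g)$.

Suppose that all the integrals \eqref{eqn:zeta} are holomorphic at $s=0$. Their values there then depend only on $\Phi_0$. Using the sections \eqref{eqn:SW section}, we obtain a sesquilinear form
\begin{equation}
B(\varphi\otimes\bar f,\varphi'\otimes\bar f')=Z(0,\Phi,f,f')
\end{equation}
on $\calW$. It is invariant under $G\times G$ and under the diagonal action of $H(F)$.

\begin{proposition}\label{prop:local}
Suppose that $\pi$ is non-singular and that all the integrals \eqref{eqn:zeta} are holomorphic at $s=0$. If $w\in\calW$ satisfies $B(w,w')=0$ for all $w'\in\calW$, then $w$ maps to zero in the coinvariants $\calW_G$.
\end{proposition}

We first study coinvariants under $P$. Let $V^j_\circ\subset V^j$ be the open set of tuples that define an injective map $E^j\to V$, and put $\calW^\circ=C_c^\infty(V^j_\circ)\otimes\bar\pi$. For $w\in\calW$ and $w'\in\calW^\circ$, set
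\begin{equation}
J_s(w,w')=\int_P\langle pw,w'\rangle\,\nu(p)^s\,d_lp.
\end{equation}
The left Haar measure is normalized so that $dg=d_lp\,du$, with $U$ of volume one. Then $J_s(pw,w')=\nu(p)^{j-s}J_s(w,w')$.

\begin{lemma}\label{lem:J}
The function $J_s(w,w')$ is a finite sum of integrals of the form \eqref{eqn:zeta}, and so is holomorphic at $s=0$. If $w$ is fixed by $U$, then $J_0(w,w')=B(w,w')$.
\end{lemma}
\begin{proof}
Let $W_0\subset W$ be the Lagrangian stabilized by $P$. Let $\calY^\circ\subset\calY$ be the open set of Lagrangians $L$ whose first projection maps onto $W/W_0$, and let $L_0$ be the kernel of $L\to W/W_0$. The second projection is injective on $L_0$: if $(y,0)\in L$ with $y\in W_0$, then $y$ is orthogonal to $\mathrm{pr}_1(L)+W_0=W$. When $L$ is the graph of $g$, we have $\mathrm{pr}_2(L_0)=W_0g$. So the map $G\to P\backslash G$ extends continuously to $\calY^\circ$. The function $\nu/\Delta$ also extends, as a locally constant function, because it compares the norms on the two sides of
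\[
\det L\simeq\det(W/W_0)\otimes\det\mathrm{pr}_2(L_0).
\]

We claim that the section \eqref{eqn:SW section} is supported in $\calY^\circ$ when $\varphi'\in C_c^\infty(V^j_\circ)$. For $g=\bfn(b)\bfm(a)u$, the coefficient $\langle\omega(g)\varphi,\varphi'\rangle$ is a multiple of
\begin{equation}\label{eqn:coefficient}
\int_{V^j_\circ}\psi(\tr bT(x))\,(\omega(u)\varphi)(xa)\,\overline{\varphi'(x)}\,dx.
\end{equation}
This vanishes unless $a$ lies in a fixed compact subset of $M_j(E)$. As $a$ and $u$ vary, only finitely many functions $(\omega(u)\varphi)(xa)\overline{\varphi'(x)}$ occur. Since $T$ is a submersion on $V^j_\circ$, the integral also vanishes unless $b$ lies in a fixed compact set. Finally, the graph of $g$ is
\[
\big\{\big((y_1,\,y_2\,{}^t\bar a)\,\bfn(-b),\ (y_1a,\,y_2)\,u\big)\ \big|\ y_1,y_2\in E^j\big\},
\]
and this formula defines a point of $\calY^\circ$, depending continuously on $(b,a,u)$, for every $a\in M_j(E)$. The claim follows.

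Now let $U'\subset U$ be an open subgroup that fixes $w$. Up to a positive constant, $J_s(w,w')$ is the integral of $\langle gw,w'\rangle\nu(g)^s$ over $PU'$. This is a sum of integrals \eqref{eqn:zeta}, for the sections \eqref{eqn:SW section} multiplied by the locally constant function $1_{PU'}\cdot(\nu/\Delta)^s$. If $U'=U$, this function equals $1$ at $s=0$.
\end{proof}

Let $q$ be the size of the residue field of $F$, and let $R=\bbC[q^{s},q^{-s}]$. For a smooth $P$-module $\mathcal X$, let $\mathcal X_R$ be the quotient of $\mathcal X\otimes R$ by the relations $px=\nu(p)^{j-s}x$. Let $\mathcal X_0=\mathcal X_R/(1-q^{-s})\mathcal X_R$ be its fibre at $s=0$.

\begin{lemma}\label{lem:open}
If $w\in\calW^\circ$ and $J_0(w,w')=0$ for all $w'\in\calW^\circ$, then $w$ vanishes in $\calW^\circ_0$.
\end{lemma}
\begin{proof}
View $w$ as a $\bar\pi$-valued function on $V^j_\circ$. The group $M\simeq\GL_j(E)$ acts freely and properly on $V^j_\circ$. So $\tilde w=\int_M\nu(a)^{-j}\,(a\cdot w)\,da$ is a locally constant function, and there is a real function $\eta\in C_c^\infty(V^j_\circ)$ with $\int_M\eta(xa)\,da=1$ for all $x$. Put $w_1=\eta\tilde w$. In $\calW^\circ_0$ we have
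\[
w_1=\int_M\nu(a)^{-j}\,a\cdot\big(\eta(\,\cdot\,a^{-1})w\big)\,da=\int_M\eta(\,\cdot\,a^{-1})\,w\,da=w.
\]
The action of $N$ commutes with multiplication by $\eta$, so
\[
0=J_0(w,\eta w_1)=\int_N\langle nw_1,w_1\rangle\,dn.
\]
The integrand has compact support, as in \eqref{eqn:coefficient}. The integral is therefore a positive multiple of the squared norm of the average of $w_1$ over a large compact open subgroup of $N$. This average is zero, and so $w_1$ vanishes in $\calW^\circ_0$.
\end{proof}

\begin{lemma}\label{lem:torsion}
The $R$-module $(\calW/\calW^\circ)_R$ is torsion.
\end{lemma}
\begin{proof}
Extend scalars to the fraction field of $R$, and stratify $V^j\setminus V^j_\circ$ by rank. By the localization principle of Bernstein and Zelevinsky, it suffices to show that, for each $x\notin V^j_\circ$, the fibre at $x$ has no twisted coinvariants under the stabilizer of $x$ in $P$.

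Let $z\in M$ act by a uniformizer of $F$ on the kernel of $x\colon E^j\to V$, and trivially on a complement. Then $z$ fixes $x$, and $\nu(z)\neq1$. The subgroup $N_z\subset G$ contracted by $z$ is the unipotent radical of a parabolic subgroup. It lies in $P$, fixes $x$, and by \eqref{eqn:weil} acts trivially on the fibre of $S(V^j)$ at $x$. So the twisted coinvariants are a quotient of the scalar extension of the Jacquet module $\bar\pi_{N_z}$, on which $z$ acts by a non-zero constant times $\nu(z)^{-s}$. This scalar is transcendental over $\bbC$. But the Jacquet module has finite length, so $z$ satisfies a non-zero complex polynomial on it. The quotient is therefore zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
After averaging, we may assume that $w$ is fixed by $U$. By Lemma~\ref{lem:torsion}, there is a non-zero $Q\in R$ such that $Qw$ is the image of some $w^\circ\in\calW^\circ_R$. Let $e$ be the order of $Q$ at $s=0$. By Lemma~\ref{lem:J}, the function $J_s(w^\circ,w')=Q(s)J_s(w,w')$ vanishes to order at least $e+1$ at $s=0$, for every $w'\in\calW^\circ$. Applying Lemma~\ref{lem:open} a total of $e+1$ times, we see that $w^\circ$ is divisible by $(1-q^{-s})^{e+1}$. Thus
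\begin{equation}\label{eqn:divisible}
Qw=(1-q^{-s})^{e+1}\sum_iQ_iw_i\qquad\text{in }\calW_R,
\end{equation}
for finitely many $Q_i\in R$ and $w_i\in\calW$.

Let $\mu$ be a $G$-invariant functional on $\calW$. We must show that $\mu(w)=0$. Write $\mu(\varphi\otimes\bar f)=\langle A\varphi,f\rangle$, with $A\colon S(V^j)\to\pi$ equivariant. Let $\mathsf P$ be the spectral measure of $\pi$. For real $s>0$, define
\[
\mu_s(\varphi\otimes\bar f)=\int_{\Herm_j(E)}|\det T|_F^s\ \langle d\mathsf P(T)A\varphi,f\rangle.
\]
The measure here has compact support, since the vectors are smooth. We have $\mu_s(py)=\nu(p)^{-s}\mu_s(y)$ for $p\in P$ and $y\in\calW$. Because $\pi$ is non-singular, $\mu_s(y)\to\mu(y)$ as $s\to0^+$.

Let $\mathsf M(s)$ be the standard intertwining operator between the unnormalized inductions from $P$ of $\nu^{-s}$ and of $\nu^{j+s}$. At $s=0$ its source contains the trivial representation, whose parameter is regular. So all the rank one factors of $\mathsf M(s)$ are holomorphic there. By the Gindikin--Karpelevich formula, $\mathsf M(s)$ acts on the $U$-fixed vector, for a suitable Haar measure, by
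\[
\gamma(s)=\prod_{i=0}^{j-1}\frac{L(1+i-2j-2s,\epsilon^i)}{L(-i-2s,\epsilon^i)}.
\]
This function has a simple zero at $s=0$.

Let $\beta_s(y)$ be the value at the identity of $\mathsf M(s)$ applied to the function $g\mapsto\mu_s(gy)$. As $s\to0^+$, the restriction of this function to $U$ stays in a finite-dimensional space and tends to the constant $\mu(y)$. Therefore
\[
\beta_s(y)\to\gamma(0)\mu(y)=0\qquad\text{for every }y\in\calW.
\]
Since $\beta_s(py)=\nu(p)^{j+s}\beta_s(y)$, we may apply $\beta_s$ to the specialization of \eqref{eqn:divisible} at $-s$. This gives $\beta_s(w)=o(s)$. On the other hand, $w$ is fixed by $U$, so $\beta_s(w)=\gamma(s)\mu_s(w)$. Dividing by $s$ and letting $s\to0^+$, we obtain $\mu(w)=0$.
\end{proof}

\section{Injectivity I}

In this section we treat the lifts of cusp forms whose genus is less than $m/2$.

\begin{proposition}\label{prop:cuspidal}
Let $2j\leq p$. Let $\pi_1,\dots,\pi_r\subset\calA_j$ be mutually orthogonal irreducible cuspidal representations, unramified outside $S$. Suppose that no $L^S(s,\pi_i)$ has a zero at $s=(m-2j+1)/2$. Then the pairing
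\begin{equation}\label{eqn:global pairing}
(w,w')\mapsto\deg\big(\Theta(w)\cdot\overline{\Theta(w')}\cdot c^{p-2j}\big)
\end{equation}
on $\bigoplus_i\calU(\pi_i)$ is non-degenerate. In particular, $\Theta$ is injective on this space.
\end{proposition}
\begin{proof}
For $j=0$, the statement is that $\deg c^p\neq0$, which holds because $-c$ is ample. Let $j\geq1$.

For a holomorphic section $\Phi$ of $\bigotimes_{v<\infty}I_v(s)$, let $\mathcal E(s,\Phi)$ be the Siegel Eisenstein series on $G_{2j}$ formed with $\Phi$ and the standard section of weight $m$ at infinity. We use the Siegel--Weil formula in the following form \cite{Ich}: if $V'$ is anisotropic of dimension $m>2j$, then the Eisenstein series of a Siegel--Weil section for $V'$ is holomorphic at $s=0$, and its value there is the theta integral.

By Kudla--Millson \cite{KM}, the cohomology class of $\phi_j$ is represented by a theta series, and the product of two such series is the restriction of the series of genus $2j$. Its integral against $c^{p-2j}$ is a theta integral for $V$, whose Siegel--Weil section at infinity is a non-zero multiple of the standard section of weight $m$; see \cite[\S5]{GS}. It follows that
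\begin{equation}\label{eqn:geometric SW}
\deg\big(\phi_j(g,\varphi)\cdot\overline{\phi_j(g',\varphi')}\cdot c^{p-2j}\big)
\end{equation}
is a fixed non-zero multiple of the doubling kernel obtained by restricting $\mathcal E(0,\Phi)$ to $G_j\times G_j$, where $\Phi$ is the section \eqref{eqn:SW section}.

Next, $\mathcal E(s,\Phi)$ is holomorphic at $s=0$ for \emph{every} $\Phi$. Indeed, since $m>2j$, the space $I_v(0)$ is spanned by the Siegel--Weil sections of the local Hermitian spaces of dimension $m$ \cite{KS}. Any collection of such spaces at the finite places, almost all of them unramified, comes from a global space $V'$ that is either totally definite or has the signature of $V$. In both cases $V'$ is anisotropic, and the section of weight $m$ is a Siegel--Weil section for it.

Now let $f,f'\in\pi=\pi_i$ be factorizable, and take all data to be unramified outside $S$. The basic identity of the doubling method \cite{GPSR,Li92} expresses the integral of the kernel $\mathcal E(s,\Phi)$ against $\bar f\otimes f'$ as
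\begin{equation}\label{eqn:doubling}
\frac{L^S\big(s+\frac{m-2j+1}2,\pi\big)}{\prod_{a=0}^{2j-1}L^S(2s+m-a,\epsilon^{m+a})}\ \prod_{v\in S}Z_v(s,\Phi_v,f_v,f'_v).
\end{equation}
For $f$ and $f'$ in different summands $\pi_i$, the integral is zero. The denominator in \eqref{eqn:doubling} is finite and non-zero at $s=0$. At a real place, $f$ and the Gaussian generate the same holomorphic discrete series. So $Z_v(0)$ is the squared $L^2$-norm of a matrix coefficient, which is finite and non-zero. At a finite place, $Z_v$ can be made a non-zero constant by taking $\Phi_v$ supported near the identity of $G_j(F_v)$.

The expression \eqref{eqn:doubling} is always holomorphic at $s=0$, and its numerator has no zero there. Hence the numerator is finite and non-zero at $s=0$, and all the local integrals at the finite places of $S$ are holomorphic there. So the pairing \eqref{eqn:global pairing} is an orthogonal sum, and its restriction to $\calU(\pi)$ is a non-zero multiple of $\bigotimes_{v\in S,\,v<\infty}B_v$. By Lemma~\ref{lem:support} and Proposition~\ref{prop:local}, each $B_v$ is non-degenerate on the local coinvariants. Their tensor product is non-degenerate and $K_S$-invariant, so it remains non-degenerate on the subspace $\calU(\pi)$ of $K_S$-fixed vectors.
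\end{proof}

\section{Raising the genus}

Let $\Pi\subset\calA_n$ be irreducible and unramified outside $S$, and put $l=2n-m$. We do not assume that $n\leq p$. Throughout this section, we assume that
\begin{equation}\label{eqn:depth}
d(\Pi)\leq\max(l,0).
\end{equation}
By Lemma~\ref{lem:L2}, the space $\Pi$ is square-integrable except in the \emph{boundary case} $d(\Pi)=l>0$. Set
\begin{equation}
r(s,\Pi)=\frac{L^S(s,\Pi)\,L^S(2s,\epsilon^m)}{L^S(s+1,\Pi)\,L^S(2s+1,\epsilon^m)}.
\end{equation}

\begin{proposition}\label{prop:raise}
\begin{enumerate}[(i)]
\item The function $L^S(s,\Pi)$ has no pole at any $s'\in\frac12\bbZ$ with $s'>|s_n|$.
\item Suppose that $l\geq0$ and that $r(s,\Pi)$ has a pole at $s_n$, of order at least two in the boundary case. Then there is an irreducible square-integrable $\Pi^+\subset\calA_{n+1}$, unramified outside $S$, which the constant term along $P_1$ embeds in the normalized induction $\Ind_{P_1}^{G_{n+1}}(\chi|\cdot|^{-s_n}\otimes\Pi)$.
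\end{enumerate}
\end{proposition}

Let $\Psi_s$ be a standard section of $\Ind_{P_1}^{G_{n+1}}(\chi|\cdot|^s\otimes\Pi)$ of weight $m$. Let $\mathcal E(s,\Psi)$ be its Eisenstein series, and $M(s)$ the intertwining operator to the representation with parameter $-s$. By Bernstein--Lapid \cite[\S2.3, \S6]{BL}, these have meromorphic continuations, and the usual formulas for constant terms hold, whether or not $\Pi$ is square-integrable.

\begin{lemma}\label{lem:casimir}
Suppose that the leading Laurent coefficient $f$ of $\mathcal E(s,\Psi)$ at a real number $s'>0$ is square-integrable. Then $s'\leq|s_n|$. If equality holds, then $f$ is holomorphic.
\end{lemma}
\begin{proof}
Fix a real place, and let $(Y_a)$ be an orthonormal basis of the space of lowering operators. On vectors of weight $m$, the Casimir operator is a constant minus a positive multiple of $\sum Y_a^*Y_a$. Its eigenvalue on the induced representation is a constant plus a positive multiple of $s^2$. By \eqref{eqn:exponents}, holomorphic vectors have the eigenvalue that corresponds to $s=1-s_{n+1}=-s_n$. Hence
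\[
\sum_a\|Y_af\|^2=C\,(s_n^2-s'^2)\,\|f\|^2
\]
for some $C>0$.
\end{proof}

\begin{lemma}\label{lem:leading}
The series $\mathcal E(s,\Psi)$ and the function $M(s)\Psi_s$ are holomorphic at every real $s'>|s_n|$. Suppose that $l\geq0$ and that $M(s)\Psi_s$ has a pole at $s_n$, of order at least two in the boundary case. Then the leading coefficient $f$ of $\mathcal E(s,\Psi)$ at $s_n$ is square-integrable, holomorphic and orthogonal to cusp forms, and $f_{P_1}$ lies in $\Ind(\chi|\cdot|^{-s_n}\otimes\Pi)$.
\end{lemma}
\begin{proof}
Let $s'>0$ with $s'\geq|s_n|$. The constant term of $\mathcal E(s,\Psi)$ along $P_1$ is the sum of $\Psi_s$, $M(s)\Psi_s$, and a third term that is absent when $\Pi$ is cuspidal. Their exponents on $\GL_1$ are $s$, $-s$ and $1-s_n$. At $s'$, the second exponent differs from the other two. So the pole of $\mathcal E(s,\Psi)$ at $s'$ has at least the order of the pole of $M(s)\Psi_s$.

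Suppose first that $\Pi$ is cuspidal. At a pole, the only cuspidal exponent of the leading coefficient is $-s'$, so this coefficient is square-integrable. Lemma~\ref{lem:casimir} then gives the first assertion for cusp forms of every genus.

In general, let $\Psi^{(t)}$ be the cuspidal component of $\Psi$ along $\GL_1^{t+1}\times G_{n-t}$, for $t\leq d(\Pi)$. The cuspidal components of $\mathcal E(s,\Psi)$ are the sums
\[
\sum_{i=0}^t\big(M(w_i^+,s)+M(w_i^-,s)\big)\Psi^{(t)},
\]
in which the term for $w_i^\pm$ has exponent
\begin{equation}\label{eqn:shuffle}
(\lambda_1,\dots,\lambda_i,\ \pm s,\ \lambda_{i+1},\dots,\lambda_t).
\end{equation}
Assume that $\Pi$ is not cuspidal, so that $t\leq l$ and $s_n=(l+1)/2$. The operator $M(w_i^+,s)$ is a product of intertwining operators for $\GL_2$, with parameters $s-\lambda_a=s+s_n-a$ for $1\leq a\leq i$. At $s'$, these parameters exceed $1$, and the operators converge absolutely, unless $s'=s_n$ and $a=l$. In that case the parameter is $1$, and the pole is at most simple.

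The operator $M(w_l^-,s)$ occurs only in the boundary case. It is the composite of $M(w_l^+,s)$ with the operator $M(s)$ for cusp forms in $\calA_{n-l}$. Since $|s_{n-l}|=(l-1)/2<s'$, the latter is holomorphic at $s'$ by the cuspidal case. So $M(w_l^-,s)\Psi^{(l)}$ has at most a simple pole at $s_n$, and none at any $s'>s_n$.

Suppose now that $\mathcal E(s,\Psi)$ has a pole at $s'$, of order at least two if $s'=s_n$ and we are in the boundary case. Then only the terms $w_i^-$ with $i<l$ contribute to the leading coefficient $f$. For these, all partial sums of \eqref{eqn:shuffle} are negative, by \eqref{eqn:exponents}. So $f$ is square-integrable. Lemma~\ref{lem:casimir} shows that $s'=s_n$ and that $f$ is holomorphic.

In all cases, $f$ is orthogonal to cusp forms because $\mathcal E(s,\Psi)$ is. Since $f$ is holomorphic, $f_{P_1}$ has exponent $-s_n$ on $\GL_1$. It is therefore the leading coefficient of $M(s)\Psi_s$.
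\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:raise}]
Let $s'>|s_n|$, or let $s'=s_n>0$. Take $\Psi$ factorizable and unramified outside $S$. The places outside $S$ contribute the factor $r(s,\Pi)$ to $M(s)\Psi_s$. At a finite place in $S$, we choose $\Psi_v$ supported in the open Bruhat cell, in such a way that the local intertwining integral, evaluated at the identity, is entire and non-zero at $s'$.

At a real place, the local operator multiplies the vector of weight $m$ by a scalar. The lowest weight module embeds in the principal series induced from the characters $\chi|\cdot|^{\lambda_1},\dots,\chi|\cdot|^{\lambda_n}$, so this scalar is a product of rank one integrals. The $2n$ short roots give spherical integrals for $\GL_2(\bbC)$, and the long root gives the integral of weight $m$ for $\SL_2(\bbR)$. Up to a non-zero constant, the product is
\[
\frac{4^{-s}\,\Gamma(2s)}{\Gamma(s+\frac{1+m}2)\Gamma(s+\frac{1-m}2)}\prod_{i=1}^n\frac1{(s-\lambda_i)(s+\lambda_i)}
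=\frac{4^{-s}\,\Gamma(2s)}{\Gamma(s+\frac{1+m}2)\,\Gamma(s+s_n)\prod_{i=1}^n(s-s_n+i)}.
\]
This is finite and non-zero at $s'$. Thus the pole of $M(s)\Psi_s$ at $s'$ has at least the order of the pole of $r(s,\Pi)$.

By Lemma~\ref{lem:leading}, the function $r(s,\Pi)$ has no real pole beyond $|s_n|$. For positive $s'\in\frac12\bbZ$, the quotient $L^S(2s,\epsilon^m)/L^S(2s+1,\epsilon^m)$ has no zero at $s'$. So if $s'>|s_n|$ and $L^S(s,\Pi)$ is holomorphic at $s'+1$, it is holomorphic at $s'$. Part (i) follows by descending induction.

For (ii), let $f$ be the form given by Lemma~\ref{lem:leading}. It is unramified outside $S$ and generates a semisimple subrepresentation of $\calA_{n+1}$. Let $\Pi^+$ be an irreducible summand. It contains no non-zero cusp form, so the constant term along $P_1$ is injective on it.
\end{proof}

\section{Injectivity II}

In this section we prove the vanishing in Theorem~\ref{thm:main}(ii), and then deduce the remaining statements of the introduction.

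\begin{lemma}\label{lem:start}
Suppose that $\SC^n_\xi\neq0$ and $n+j(\xi)\geq m$. Then there is an irreducible $\Pi\subset\calA_n$ that is a quotient of $\calS_n$, with $\xi_\Pi=\xi$ and $d(\Pi)\leq n-j(\xi)\leq2n-m$.
\end{lemma}
\begin{proof}
Let $\lambda$ be a non-zero functional on $\SC^n$ that vanishes on all eigenspaces other than $\SC^n_\xi$. By Theorem~\ref{thm:modularity}, the rule $\varphi\mapsto\lambda(\phi_n(\cdot,\varphi))$ defines a non-zero $G_n(\bbA_f)$-equivariant map $\calS_n\to\calA_n$, on which $\bbT$ acts through $\xi$. Let $\calV$ be its image. Since $\lambda$ vanishes on $c^{n-i}\SC^i$ for $i<j(\xi)$, we have $d(\calV)\leq n-j(\xi)\leq l$, where $l=2n-m$. It suffices to find an irreducible direct summand of $\calV$.

Let $\calV_0\subset\calV$ be the subspace of square-integrable forms. It is admissible and unitary, hence semisimple. By Lemma~\ref{lem:L2}, the Petersson product defines an equivariant projection $\calV\to\calV_0$. So we are done if $\calV_0\neq0$. Otherwise $l>0$, and the constant term along $P_l$ is injective on $\calV$, again by Lemma~\ref{lem:L2}. This constant term is cuspidal on $G_{n-l}$, and $|\det|^{m/2}$ is the square root of the modulus character of $P_l$. Thus $\calV$ embeds in a unitarily induced representation, and is itself semisimple.
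\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $n>p-j$, so that $l=2n-m\geq k(\xi)\geq0$. Suppose that $\SC^n_\xi\neq0$, and let $\Pi_n=\Pi$ be as in Lemma~\ref{lem:start}. The set \eqref{eqn:points} consists of the numbers $s_N$ with $N\geq n$. Since $k(\xi)\leq l$, the function $L^S(s,\xi)=L^S_\red(s,\xi)\zeta_{[k(\xi)]}(s)$ has no zero at any of them.

We first construct irreducible square-integrable spaces $\Pi_N\subset\calA_N$ for all $N>n$, such that
\begin{equation}\label{eqn:tower}
L^S(s,\Pi_N)=L^S(s,\xi)\,\zeta_{[2N-m]}(s).
\end{equation}
For $N=n$, this identity is \eqref{eqn:matching}. Given $\Pi_N$, we have
\begin{equation}\label{eqn:two factors}
r(s,\Pi_N)=\frac{L^S(s,\xi)}{L^S(s+1,\xi)}\cdot\frac{\zeta_{[2N-m]}(s)\,L^S(2s,\epsilon^m)}{\zeta_{[2N-m]}(s+1)\,L^S(2s+1,\epsilon^m)}.
\end{equation}
The second factor has a simple pole at $s_N$. It comes from $\zeta_{[2N-m]}$ if $2N>m$, and from $L^S(2s,\epsilon^m)=\zeta^S_F(2s)$ if $2N=m$. By Proposition~\ref{prop:raise}(i) and \eqref{eqn:tower}, the function $L^S(s,\xi)$ has no pole at $s_N+1$. So the first factor has no zero at $s_N$, and $r(s,\Pi_N)$ has a pole there.

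The boundary case can occur only for $N=n$. It forces $n-j=l$, that is, $k(\xi)=l>0$. Then $L^S(s,\xi)$ has a pole at $s_n$, and the pole of \eqref{eqn:two factors} has order at least two. So Proposition~\ref{prop:raise}(ii) applies in every case, and we put $\Pi_{N+1}=\Pi_N^+$. Its embedding in the induced representation shows that \eqref{eqn:tower} holds for $N+1$.

Now fix $t>m$, and let $N=n+t$. By Section~\ref{sec:holomorphic}, the composite of the $t$ successive constant terms is the constant term along $P_t$. Restricting it to $G_n$, we obtain a surjection
\begin{equation}\label{eqn:siegel operator}
\Pi_N\longrightarrow\chi(\det)|\det|^{m/2}\otimes\Pi
\end{equation}
that is equivariant for the finite adelic points of $\GL_{t/E}\times G_n$.

At a real place, the forms in $\Pi_N$ generate the unitary lowest weight module that is also generated by the Gaussian on $(\bbC^m)^N$. The minors of size $m+1$ in the Lie algebra of the Siegel unipotent radical annihilate this module, because they act on Schwartz functions by the minors of $T(x)$. So every matrix that occurs in $\Pi_N$ has rank at most $m$. Choose such a matrix $T$ of maximal rank $r\leq m$, and let $V'$ be the non-degenerate quotient of the Hermitian space it defines. Then $V'$ is a totally positive definite space over $E$ of dimension $r$.

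Let $v$ be a finite place that does not split in $E$. By Lemma~\ref{lem:support}, the support of the spectral measure of $\Pi_{N,v}$ contains $T$ and consists of matrices of rank at most $r$. By Theorem~\ref{thm:rank}, the measure is concentrated on the orbit of $T$, and $\Pi_{N,v}$ is a quotient of $S(V_v'^N)$, for some character $\chi'$. Together with \eqref{eqn:siegel operator}, this gives a non-zero equivariant map
\begin{equation}\label{eqn:distribution}
S(V_v'^t)\otimes S(V_v'^n)\longrightarrow\chi_v(\det)|\det|^{m/2}\otimes\Pi_v.
\end{equation}

View this map as a distribution on $V_v'^t$, and let $a$ be the largest rank of a point in its support. A $\GL_t(E_v)$-orbit of rank $a$ is open in $Y^t$, for a subspace $Y\subset V'_v$ of dimension $a$. Since $a<t$, the determinant is surjective on its stabilizers, so the only relatively invariant distributions on the orbit are the multiples of the Haar measure of $Y^t$. By \eqref{eqn:weil} and the localization principle, it follows that
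\[
\chi'|\cdot|^{r/2-a}=\chi_v|\cdot|^{m/2}.
\]
As $r\leq m$, we conclude that $a=0$, $r=m$ and $\chi'=\chi_v$. So \eqref{eqn:distribution} factors through evaluation at $0\in V_v'^t$, and $\Pi_v$ is a quotient of $S(V_v'^n)$.

By construction, $\Pi_v$ is also a quotient of $S(V_v^n)$. The conservation relation \cite{SZ} says that the dimensions of the first occurrences of $\Pi_v$ in the two Witt towers of the parity of $m$ add up to $4n+2$. Since $2m\leq4n$, the spaces $V_v$ and $V'_v$ lie in the same tower, and so they are isomorphic.

Thus $V$ and $V'$ are isomorphic at every place other than $\sigma_1$, where their signatures are $(p,1)$ and $(m,0)$. The ratio of their determinants then fails to be a local norm from $E$ at exactly one place, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $j\leq n\leq p-j$, so that $k=m-2j\geq1$. The point $s'=(k+1)/2$ belongs to the set \eqref{eqn:points}. Hence $L^S(s,\xi)=L^S_\red(s,\xi)\zeta_{[k]}(s)$ has a pole at $s'$.

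We claim that only the terms with $i=j$ contribute to \eqref{eqn:span}. Those with $i<j$ vanish by the definition of $j$. Suppose that $\pi\subset\calA_i$ is cuspidal, with $\xi_\pi=\xi$ and $j<i\leq n$. Then $|2i-m|\leq k-2$, so $\zeta_{[2i-m]}$ is finite and non-zero at $s'$. By \eqref{eqn:matching}, $L^S(s,\pi)$ has a pole at $s'$. But $|s_i|\leq(k-1)/2<s'$, which contradicts Proposition~\ref{prop:raise}(i). This proves the claim.

Therefore $\SC^n_\xi=c^{n-j}\SC^j_\xi$, and $\SC^j_\xi$ is the sum of the spaces $\Theta(\pi)$ with $\pi\subset\calA_j$ and $\xi_\pi=\xi$. For these $\pi$, we have $L^S(s,\pi)=L^S_\red(s,\xi)$, which has no zero at $s'$. By Proposition~\ref{prop:cuspidal}, for each non-zero $\alpha\in\SC^j_\xi$ there is a class $\beta\in\SC^j_\xi$ such that
\[
\deg\big(c^{n-j}\alpha\cdot c^{p-n-j}\bar\beta\big)\neq0.
\]
So $c^{n-j}\alpha$ is not numerically trivial.
\end{proof}

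For the corollaries, we use two further facts. First, if $\tau$ is a unitary cuspidal representation of $\GL_d(\bbA_E)$, then $L^S(s,\tau)$ has no zero with $\mathrm{Re}(s)\geq1$, and an isobaric sum is determined by almost all of its Satake parameters \cite{JS}. Second, if $2j<m$, a cuspidal $\pi\subset\calA_j$ is a discrete series at infinity, and its base change, twisted by $\chi^{-1}$, has the form $\boxplus\tau'_i[k'_i]$ \cite{Lab,Mok}. By \eqref{eqn:exponents}, the infinitesimal character of this sum at each complex embedding is
\begin{equation}\label{eqn:inf char}
\pm\tfrac{m-1}2,\ \pm\tfrac{m-3}2,\ \dots,\ \pm\tfrac{m-2j+1}2.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:central}]
Suppose that neither (a) nor (b) holds for any $i$. The infinitesimal character of the parameter is regular, so at most one $\tau_i$ is trivial, and its length $k'$ has the parity of $m$. Put $k'=0$ if there is none. Write $L^S(s,\xi)=L_1(s)\zeta_{[k']}(s)$. On the set \eqref{eqn:points}, the function $L_1$ is a product of values $L^S(s_*,\tau_i)$ with $\tau_i$ non-trivial and
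\[
s_*\in1-\tfrac12\big(k_i-|m-2n|\big)+\bbZ_{\geq0}.
\]
By our assumption and the first fact above, $L_1$ has no zero on this set.

If $2j<m$, the second fact and \eqref{eqn:matching} show that the parameter contains $1[m-2j]$. So $k'=k(\xi)$ and $L^S_\red=L_1$.

If $2j\geq m$, then $L^S_\red=L_1\zeta_{[k']}$. We claim that $k'\leq2n-m$. Otherwise $(k'+1)/2$ lies in \eqref{eqn:points}, and exceeds $s_n\geq s_j$. For a cuspidal $\pi\subset\calA_j$ with $\xi_\pi=\xi$, the function $L^S(s,\pi)=L_1\zeta_{[k']}\zeta_{[2j-m]}$ would then have a pole at this point, contrary to Proposition~\ref{prop:raise}(i).

In both cases, $L^S_\red$ has no zero in \eqref{eqn:points}. By Theorem~\ref{thm:main}, the space $\SC^n_\xi$ contains no non-zero numerically trivial class.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:auto}]
(i) Numerically trivial classes are stable under $\bbT$, so we may consider one eigenspace $\SC^n_\xi$ at a time. We have $L^S_\red(s,\xi)=L^S(s,\pi)$ for a cuspidal $\pi\subset\calA_j$ with $j\leq n$. A summand $\tau'_i[k'_i]$ of its base change contributes strings of $k'_i$ consecutive numbers to \eqref{eqn:inf char}, so $k'_i\leq j$. Thus $L^S(s,\pi)$ has no real zero with $s\geq(j+1)/2$. As $m-2n\geq n\geq j$, Theorem~\ref{thm:main} applies.

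(ii) If $k(\xi)\geq2$, then \eqref{eqn:matching} shows that $\xi$ has Satake parameters of absolute value different from one. So $2j\geq m-1$, and $\SC^n_\xi=0$ for $2n\leq m-2$. The Euler product $L^S_\red(s,\xi)$ converges absolutely for $s>1$. If $2n\geq m+2$, the hypothesis of Theorem~\ref{thm:main} therefore holds, and $n>p-j$.
\end{proof}

\end{document}
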